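\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prg}{}[section]
\numberwithin{equation}{section}
\newcommand{\Qq}{\mathbb Q}\newcommand{\OQ}{\overline{\mathbb Q}}
\newcommand{\Cc}{\mathbb C}\newcommand{\Pp}{\mathbb P}\newcommand{\Rr}{\mathbb R}
\newcommand{\LL}{\mathcal L}\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}\newcommand{\cN}{\mathcal N}\newcommand{\cJ}{\mathcal J}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\z}{\mathbf z}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\cc}{\mathbf c}
\newcommand{\dd}{\mathbf d}\newcommand{\ff}{\mathbf f}\newcommand{\XX}{\mathbf X}
\newcommand{\eps}{\varepsilon}\newcommand{\kdots}{,\ldots ,}
\DeclareMathOperator{\ess}{ess}\DeclareMathOperator{\mult}{mult}
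\DeclareMathOperator{\Prob}{Prob}

\title[Intervals in the Quantitative Subspace Theorem]
{The optimal number of intervals in the Quantitative Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J87, 11J68, 11J25}
\keywords{Diophantine approximation, Subspace Theorem}

\begin{document}

\begin{abstract}
In 2013, Evertse and Ferretti proved a quantitative Absolute Parametric Subspace Theorem for twisted heights $H_Q$ built from $R$ linear forms in $n$ variables. Its core is an interval result: the large $Q$ for which $H_Q(\x)\le Q^{-\delta}$ has a solution outside one exceptional subspace lie in $O(4^nn^{10}\delta^{-2}\log (R/\delta))$ intervals $[Q_l,Q_l^{\omega})$, where $\omega$ depends on $\delta$ and $R$.

We show that $O(n\delta^{-2}\log R)$ intervals suffice, with $\omega$ depending only on $n$. For $R\ge n^2$ and $\delta\le 1/10$ this number is best possible up to an absolute constant, however large $\omega$ is taken. For the number of subspaces we deduce the bounds $O(n^4\delta^{-3}\log (n/\delta)\log R)$ and $O_n(\delta^{-3}\log R)$. The proof follows the method of Faltings and W\"ustholz, with a product theorem in which the required ratio of the degrees is independent of the number of factors.
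\end{abstract}

\maketitle

\section{Introduction}

\begin{prg}
Let $K$ be a number field. Suppose that at each place $v$ of $K$ we are given independent linear forms $L_1^{(v)}\kdots L_n^{(v)}$, drawn from a set of at most $R$ forms, and real weights $c_{1v}\kdots c_{nv}$ with sum $0$, almost all weights being zero. These data define twisted heights
\[
H_Q(\x)=\prod_v\max_{1\le i\le n}\|L_i^{(v)}(\x)\|_vQ^{-c_{iv}}\qquad (Q\ge 1),
\]
which extend to $\OQ^n$. The Subspace Theorem of Schmidt \cite{S72} and its $p$-adic generalization are consequences of the \emph{Absolute Parametric Subspace Theorem}. This says that for each $\delta>0$ there are finitely many proper subspaces of $\OQ^n$ such that, for every large $Q$, one of them contains all solutions of
\begin{equation}\label{1.1}
H_Q(\x)\le Q^{-\delta}.
\end{equation}
In quantitative statements one normalizes the weights by $\sum_v\max_ic_{iv}\le 1$ and inserts a determinant factor in \eqref{1.1}; see Section \ref{s2}.
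\end{prg}

\begin{prg}
The first bound for the number of subspaces in the Subspace Theorem is due to Schmidt \cite{S89}. For the parametric version, Evertse and Schlickewei \cite{ES} obtained $4^{(n+8)^2}\delta^{-n-4}\log 2R\,\log\log 2R$ subspaces, and Evertse and Ferretti \cite{EF} reduced this to
\begin{equation}\label{1.2}
10^62^{2n}n^{10}\delta^{-3}\log (3\delta^{-1}R)\log (\delta^{-1}\log 3R).
\end{equation}
The central theorem of \cite{EF}, from which \eqref{1.2} is derived, is an \emph{interval result}. There is one proper subspace $T$ such that those $Q$ above an explicit threshold for which \eqref{1.1} has a solution outside $T$ lie in $m$ intervals $[Q_l,Q_l^{\omega})$, where
\begin{equation}\label{1.3}
m=\big[10^52^{2n}n^{10}\delta^{-2}\log (3\delta^{-1}R)\big],\qquad \omega=\delta^{-1}\log 3R .
\end{equation}
Evertse \cite[Section 2]{Ev10} raised the question of a polynomial dependence on $n$. Recently Stephan \cite{St} made the interval result uniform in the weights, with $O(\delta^{-2}\log\delta^{-1})$ intervals, and applied it to the complexity of expansions of algebraic numbers. He pointed out that $\delta^{-2}$ is the limit of Roth's method.
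\end{prg}

\begin{prg}
In this paper we determine the order of magnitude of the number of intervals in all three parameters. Let $m(n,R,\delta,\omega)$ be the least $m$ for which the interval result holds for all number fields, linear forms and weights. Theorems \ref{t:int} and \ref{t:low} below imply the following.

\begin{thm}
There is an absolute constant $A$ such that for $n\ge 2$, $R\ge n^2$, $0<\delta\le 1/10$ and every $\omega\ge\exp (n^{An})$,
\[
\tfrac{1}{20000}\,n\delta^{-2}\log R\le m(n,R,\delta,\omega)\le 35000\,n\delta^{-2}\log R .
\]
\end{thm}

The upper bound holds for all $R\ge n$ and $0<\delta\le 1$, with the hypotheses and the threshold of \cite{EF}. It also holds with $\omega=(n/\delta)^{An^3}$. As a consequence, \eqref{1.2} can be replaced by
\[
O\big(n^4\delta^{-3}\log (n/\delta)\log R\big),\qquad\text{and also by}\qquad O_n\big(\delta^{-3}\log R\big).
\]

Several questions remain open. We do not determine the order of the number of \emph{subspaces}: the best exponent of $\delta^{-1}$ lies between $2$ and $3$. We do not know whether $O(n\delta^{-2}\log R)$ intervals suffice with $\omega=2$. For $R$ between $2n$ and $n^2$ our two bounds may differ by a factor of order $\log n$, and for $R<2n$ we give no lower bound. Finally, the lower bound uses fields of large degree and says nothing about a fixed field.
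\end{prg}

\begin{prg}
We sketch the proof. Unlike \cite{EF}, we do not pass to an exterior power. Like Faltings and W\"ustholz \cite{FW}, we place solutions $\x_1\kdots\x_m$ on subvarieties $Z_1\kdots Z_m$ of small height and construct an auxiliary polynomial on $Z_1\times\cdots\times Z_m$. As explained in \cite{EF,Ev10}, a direct quantification of this method gives poor bounds, because the degrees of the $Z_l$ become very large. We avoid the losses in four ways.

First, the auxiliary polynomial is constructed by chaining, as in probability theory, over the binary digits of the weights. This works on arbitrary subvarieties once $m\gg n\delta^{-2}\log R$. Second, we control the degrees of the $Z_l$ by multiplier ideals, in the manner of Bombieri, Skoda and Esnault--Viehweg (see \cite{EV83,Laz}). Third, we prove a variant of Faltings' Product Theorem \cite{Fa} in which the ratio of consecutive degrees is independent of $m$, and the loss in the heights is only exponential in $m$. For the usual explicit versions see \cite{Ev95,Fe,Re}; our choice of the orders of differentiation follows Nakamaye \cite{Na}. Fourth, we show that differentiating along $Z_l$ costs at most a bounded multiple of what is gained on $Z_l$. This makes $\omega$ independent of $\delta$.

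For the lower bound we obtain a curve from Dyson's Lemma \cite{EV84} and the duality theorem of \cite{BDPP}, and specialize it at $[n/2]$ algebraic points. Passing from movable curves to algebraic points is familiar from the theory of globally valued fields; see \cite{Sz}.
\end{prg}

\begin{prg}
Sections \ref{s2} and \ref{s3} contain the statements. In Section \ref{s4} the upper bounds are reduced to Theorem \ref{t:int}, which is proved in Sections \ref{s5}--\ref{s12}. The lower bound is proved in Section \ref{s13}. Except in that last section, constants implied by $O$ and $\ll$ are absolute, and so are $A,A_1,A_2,\ldots$.
\end{prg}

\section{Results for twisted heights}\label{s2}

\begin{prg}
For a place $v\in M_K$ of a number field $K\subset\OQ$, let $|\cdot|_v$ extend the usual absolute value of $\Qq$ at the place below $v$. Put $n_v:=[K_v:\Qq_v]/[K:\Qq]$ and $\|\cdot\|_v:=|\cdot|_v^{n_v}$. Let $n\ge 2$. We consider linear forms $\LL=(L_i^{(v)})$ in $X_1\kdots X_n$ over $K$ and reals $\cc=(c_{iv})$, where $v\in M_K$ and $i=1\kdots n$, and reals $R,\delta$, such that
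\begin{gather}
\label{2.1}
L_1^{(v)}\kdots L_n^{(v)}\ \text{are linearly independent for each }v,\\
\label{2.2}
\textstyle\bigcup_v\{L_1^{(v)}\kdots L_n^{(v)}\}=\{L_1\kdots L_r\},\quad r\le R,\qquad 0<\delta\le 1,\\
\label{2.3}
\textstyle\text{almost all }c_{iv}\text{ are }0,\qquad\sum_ic_{iv}=0\ \text{for each }v,\qquad\sum_v\max_ic_{iv}\le 1.
\end{gather}
Put
\begin{gather*}
\Delta_\LL:=\prod_v\|\det (L_1^{(v)}\kdots L_n^{(v)})\|_v,\qquad
H_\LL:=\prod_v\max_{i_1<\cdots<i_n}\|\det (L_{i_1}\kdots L_{i_n})\|_v,\\
C_0:=\max (H_\LL^{1/R},n^{1/\delta}).
\end{gather*}
For $\x\in E^n$, with $E$ a finite extension of $K$, the twisted height is
\[
H_{\LL,\cc,Q}(\x):=\prod_{v\in M_K}\ \prod_{w\in M_E,\,w|v}\ \max_i\|L_i^{(v)}(\x)\|_wQ^{-c_{iv}n_w/n_v}.
\]
We write
\[
\Pi(Q):=\{\x\in\OQ^n:\ H_{\LL,\cc,Q}(\x)\le\Delta_\LL^{1/n}Q^{-\delta}\}.
\]
The weight of a subspace $U\subseteq\OQ^n$ is $w(U):=\sum_v\min_I\sum_{i\in I}c_{iv}$. Here $I$ runs through the sets for which the $L_i^{(v)}$ $(i\in I)$ restrict to a basis of the dual of $U$. Among the proper subspaces maximizing $w(U)/(n-\dim U)$ there is a unique one of least dimension, and it is defined over $K$ \cite[Lemma 15.2]{EF}. We denote it by $T$.
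\end{prg}

\begin{prg}
With a sufficiently large absolute constant $A$, define $\omega_0=\omega_0(n,\delta)$ by
\begin{equation}\label{2.4}
\log\omega_0:=\min\big(An^3\log (n/\delta),\ n^{An}\big).
\end{equation}
The next two theorems improve Theorems 2.1 and 2.3 of \cite{EF}.

\begin{thm}\label{t:sub}
Assume \eqref{2.1}--\eqref{2.3}. There are proper subspaces $T_1\kdots T_{t_0}$ of $\OQ^n$, defined over $K$, with
\[
t_0\le 2\cdot 10^5\,n\delta^{-3}\log R\cdot\log\omega_0,
\]
such that for each $Q\ge C_0$ the set $\Pi(Q)$ lies in one of them.
\end{thm}

\begin{thm}\label{t:int}
Assume \eqref{2.1}--\eqref{2.3} and put $m_0:=[35000\,n\delta^{-2}\log R]$. There are reals $C_0\le Q_1<\cdots<Q_{m_0}$ such that every $Q\ge 1$ with $\Pi(Q)\not\subset T$ satisfies
\[
Q\in[1,C_0)\cup[Q_1,Q_1^{\omega_0})\cup\cdots\cup[Q_{m_0},Q_{m_0}^{\omega_0}).
\]
\end{thm}

By subdividing, we get $O(n^4\log n\cdot\delta^{-2}\log R)$ intervals with the exponent $\omega$ of \eqref{1.3}, and $O_n(\delta^{-2}\log R)$ intervals with $\omega=2$. In the opposite direction we have the following.

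\begin{thm}\label{t:low}
Let $n\ge 2$, $R\ge 2n$, $0<\delta\le 1/10$ and $\omega>1$. There exist $K,\LL,\cc$ with \eqref{2.1}--\eqref{2.3} and $T=\{\mathbf 0\}$, and reals $Q_1\kdots Q_m$ with
\[
m\ge 10^{-4}n\delta^{-2}\log (R/n),\qquad Q_1\ge C_0,\qquad Q_{l+1}\ge Q_l^{\omega}\quad (l<m),
\]
such that $\Pi(Q_l)\ne\{\mathbf 0\}$ for $l=1\kdots m$.
\end{thm}
\end{prg}

\section{Applications to Diophantine inequalities}\label{s3}

Let $S\subset M_K$ be finite, and extend $\|\cdot\|_v$ to $\OQ$ for $v\in S$. For $v\in S$ let $L_1^{(v)}\kdots L_n^{(v)}$ be independent linear forms with algebraic coefficients, at most $R$ forms in all. Suppose that the coefficients of each form generate an extension of $K$ of degree at most $D$, and that together with $1$ they form a vector of absolute height at most $H^*$. Let $d_{iv}\le 0$ be reals with total sum $-n-\eps$, where $0<\eps\le 1$. Writing $H$ for the absolute multiplicative height, consider the system
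\begin{equation}\label{3.1}
\max_{\sigma\in{\rm Gal}(\OQ/K)}\frac{\|L_i^{(v)}(\sigma\x)\|_v}{\|\sigma\x\|_v}\le\|\det (L_1^{(v)}\kdots L_n^{(v)})\|_v^{1/n}H(\x)^{d_{iv}}\quad (v\in S,\ i\le n)
\end{equation}
in $\x\in\OQ^n$. Put $C_1:=\max ((H^*)^{1/3RD},n^{n/\eps})$ and $\omega_1:=\omega_0(n,\eps/(n+\eps))$.

\begin{thm}\label{t:app}
The solutions of \eqref{3.1} with $H(\x)\ge C_1$ lie in $O(n^4\eps^{-3}\log (RD)\log\omega_1)$ proper subspaces defined over $K$. Outside one proper subspace defined over $K$, their heights lie in $O(n^3\eps^{-2}\log (RD))$ intervals $[H_l,H_l^{\omega_1})$.
\end{thm}

\section{Proofs of Theorems \ref{t:sub} and \ref{t:app}}\label{s4}

We assume Theorem \ref{t:int}. By the gap principle \cite[Proposition 4.2]{EF}, if $Q'\ge n^{1/\delta}$, then one proper subspace defined over $K$ contains $\Pi(Q)$ for all $Q\in[Q',Q'^{\,1+\delta/2})$. Each $[Q_l,Q_l^{\omega_0})$ is covered by at most $1+3\delta^{-1}\log\omega_0$ such intervals. Counting $T$ as well, we get at most $5m_0\delta^{-1}\log\omega_0$ subspaces. This proves Theorem \ref{t:sub}.

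In \cite[Section 5]{EF}, a pair $(\LL,\cc)$ over a finite Galois extension of $K$ is attached to \eqref{3.1}. It satisfies \eqref{2.1}--\eqref{2.3} with $6(RD)^2$ in place of $R$ and $\delta=\eps/(n+\eps)$, and it has $C_0\le C_1^{1+\eps/n}$. All conjugates over $K$ of a solution $\x$ lie in $\Pi(H(\x)^{1+\eps/n})$. Apply Theorems \ref{t:sub} and \ref{t:int} to this pair, and replace each subspace by the intersection of its conjugates over $K$. This gives Theorem \ref{t:app}.\qed

\section{Notation and simple facts}\label{s5}

The letter $e$ always denotes a degree. Varieties are irreducible and, unless stated otherwise, defined over $\OQ$.

\begin{prg}{\bf Norms and heights.}
We let $w$ run through the places of a number field $E\supseteq K$ containing all numbers under consideration, and $v$ is the place of $K$ below $w$. We write $\int\phi_w$ for $\sum_wn_w\phi_w$. Put $\epsilon_w:=1$ if $w$ is infinite and $\epsilon_w:=0$ otherwise, so that $\int\epsilon_w=1$. Let $\Cc_w$ be the completed algebraic closure of $E_w$.

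For a vector $\y$, let $|\y|_w$ be its maximum norm and $h(\y):=\int\log|\y|_w$. For a non-zero polynomial $F$, let $|F|_w$ be its supremum on the unit polydisc over $\Cc_w$, and $h(F):=\int\log|F|_w$. For a tuple of polynomials we take the maximum of the norms. If $F$ has $N$ terms and coefficient vector $\ba$, then $|\ba|_w\le|F|_w\le N^{\epsilon_w}|\ba|_w$. Multiplication by a monomial preserves $|F|_w$, and $|\partial F/\partial X_i|_w\le(\deg F)^{\epsilon_w}|F|_w$.
\end{prg}

\begin{prg}{\bf Heights of varieties.}
On a product of projective spaces, equip $\mathcal O(\dd)$, where $\dd=(d_1\kdots d_m)$ has positive entries, with the metrics given by the maximum norms. On a single projective space we take $\mathcal O(1)$. An effective cycle $Y$ then has a degree $\deg Y$ and a height $h(Y)\ge 0$, both additive in $Y$ \cite{BGS,Zh}. A point has height $\sum_ld_lh(\y_l)$, and the whole space has height $0$. If $F$ has multidegree $a\dd$ and does not vanish on the variety $Y$, where $\dim Y\ge 1$, then
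\begin{equation}\label{bez}
\deg (Y\cdot F)=a\deg Y,\qquad h(Y\cdot F)\le a\,h(Y)+h(F)\deg Y .
\end{equation}
Let $\ess Y$ be the infimum of the $\lambda$ such that the points of height at most $\lambda$ are Zariski dense in $Y$. For $k=\dim Y$, Zhang's inequalities \cite[Theorem 1.10]{Zh} give
\begin{equation}\label{zh}
\ess Y+k\inf_{y\in Y}h(y)\le h(Y)/\deg Y\le(k+1)\ess Y .
\end{equation}
We denote by $I(Y)_e$ the space of forms of degree $e$ vanishing on $Y$.

\begin{lemma}\label{l:ht}
{\rm (i)} Let $Z$ be a component, of codimension $s$, of the zero set of a family of forms of degree at most $e$ and height at most $\lambda$. Then $\deg Z\le e^s$ and $\ess Z\le h(Z)\le se^{s-1}\lambda$.

{\rm (ii)} If linear equations of height at most $\lambda$ in $N$ unknowns have a solution space of dimension $k\ge 1$, then they have a non-zero solution of height at most $N\lambda/k+1$.

{\rm (iii)} Let $Y\subseteq\Pp^{p-1}$ with $p\le n$, and let $\lambda\ge 1$, $\lambda>\ess Y$. Then $I(Y)_e$, if non-zero, has a basis which as a tuple has height at most $(2e)^{2n}\lambda$.
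\end{lemma}

\begin{proof}
For (i), start with the whole space. Intersect $s$ times with a form of the family not vanishing on the current variety, keep a component containing $Z$, and use \eqref{bez}, \eqref{zh}. Part (ii) follows from (i) with $e=1$ and \eqref{zh}.

For (iii), let $k\le(e+1)^{n-1}$ be the codimension of $I(Y)_e$. This space is defined by vanishing at $k$ points $\y_j\in Y$ of height less than $\lambda$. Evaluate the monomials of degree $e$ at the $\y_j$. The vector of $k\times k$ minors of the resulting matrix has height at most $k(e\lambda+\log k)$. By Cramer's rule, $I(Y)_e$ has a basis whose non-zero coefficients are, up to sign, among these minors.
\end{proof}
\end{prg}

\begin{prg}{\bf Filtrations.}
A filtration on a finite-dimensional space $V$ is a function $\nu$ such that, for some basis $(f_i)$ with all $\nu(f_i)\in\Rr$, we have $\nu(\sum a_if_i)=\min\{\nu(f_i):a_i\ne 0\}$. Such a basis is called \emph{adapted}. Any two filtrations have a common adapted basis. The mean $\bar\nu(V)$ of $\nu$ over an adapted basis is independent of that basis, and the mean over an arbitrary basis is at most $\bar\nu(V)$. Filtrations pass to subspaces by restriction, to quotients by maximizing over lifts, and to tensor products by adding the values on adapted bases.

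If $V$ carries finitely many filtrations, its \emph{slope} $\mu(V)$ is the sum of their means. The quantity $\mu(V)\dim V$ is additive in exact sequences. The space is \emph{semistable} if no subspace has larger slope, or equivalently if no quotient has smaller slope. Tensor products of semistable spaces over $\OQ$ are semistable \cite[Theorem 4.1]{FW}.
\end{prg}

\section{The semistable quotient}\label{s6}

Until the end of Section \ref{s12} we assume \eqref{2.1}--\eqref{2.3}. We order the forms so that $c_{1v}\le\cdots\le c_{nv}=:\gamma_v$. Thus $\sum_v\gamma_v\le 1$ and $|c_{iv}|\le n\gamma_v$. A linear change of variables over $K$ leaves $\Delta_\LL,H_\LL$ unchanged, so we may assume that $X_1\kdots X_n$ occur in $\LL$. Then each $L_i$ has Euclidean height at most $n^{1/2}H_\LL$. By \cite[Proposition 17.5]{EF}, the Pl\"ucker vector of $T$ has Euclidean height at most $(n^{1/2}H_\LL)^{4^n}$.

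Put $p:=n-\dim T$, and let $T^\perp$ be the space of linear forms vanishing on $T$. Let $(L_1'\kdots L_n')$ be an ordered basis taken from $\{L_1\kdots L_r\}$. There are exactly $p$ indices $i_1<\cdots<i_p$ for which $L_i'|_T$ depends on the preceding $L_j'|_T$. They give a unique basis of $T^\perp$ of the shape
\begin{equation}\label{6.1}
M_k=L_{i_k}'-\sum_{j<i_k,\ j\notin\{i_1\kdots i_p\}}\alpha_{kj}L_j'\qquad (k=1\kdots p).
\end{equation}
We use one of these bases as coordinates, and so identify $\OQ^n/T$ with $\OQ^p$.

Consider all $\alpha_{kj}$ and all entries of the transition matrices between the bases \eqref{6.1}. These are $R^{O(n)}$ numbers $\alpha$. By Cramer's rule each has logarithmic height at most $2^{O(n)}\log 2H_\LL$. Put $\beta_w:=\epsilon_w\log n+\log\max_\alpha (1,|\alpha|_w)$. Then for suitable $A_1$,
\[
\max\Big(\int\beta_w,\ n^2,\ \log\Delta_\LL\Big)\le B:=R^{A_1n}\log 2H_\LL .
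\]

Let $M_k^{(v)}$ be the basis \eqref{6.1} belonging to $(L_1^{(v)}\kdots L_n^{(v)})$, and put $c_{kv}':=c_{i_k,v}$. For $t\ge 0$ define
\[
|\y|_{w,t}:=\max_k|M_k^{(v)}(\y)|_w\exp(-tc_{kv}'/n_v)\quad(\y\in\Cc_w^p),\qquad h_t(\y):=\int\log|\y|_{w,t}.
\]
We have
\begin{equation}\label{6.2}
\big|\log|\y|_{w,t}-\log|\y|_w\big|\le\beta_w+nt\gamma_v/n_v .
\end{equation}
Call $t$ \emph{critical} if $h_t(\x)\le-\delta t/2$ for some non-zero $\x\in\OQ^p$. By \eqref{6.1} and the ordering of the weights, the image $\bar\y$ of $\y\in\OQ^n\setminus T$ satisfies $h_{\log Q}(\bar\y)\le\log H_{\LL,\cc,Q}(\y)+B$. Hence
\begin{equation}\label{6.3}
\text{if }\Pi(Q)\not\subset T\text{ and }\log Q\ge 4B/\delta,\text{ then }\log Q\text{ is critical.}
\end{equation}
By \eqref{6.2}, $h_t$ is bounded below. So for each critical $t$ we can fix $\x=\x(t)\ne\mathbf 0$ and $\delta(t)$ with
\begin{equation}\label{6.4}
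h_t(\x)=-\delta(t)\,t\le 1+\inf h_t,\qquad\delta(t)\ge\delta/2 .
\end{equation}

A \emph{weighting} is a function $u:\{L_1\kdots L_r\}\to\Rr_{\ge 0}$ with linearly independent support and sum at most $n$. Extend the support to an ordered basis $(L_i')$ along which $u$ is non-increasing. Let $\nu_u$ be the monomial valuation in the variables $L_i'$ with $\nu_u(L_i')=u(L_i')$; it does not depend on the extension. On the space $\cS_d$ of forms of degree $d$ on $\OQ^p$, it is the monomial valuation in the variables \eqref{6.1} with $\nu_u(M_k)=u(L_{i_k}')$.

For $\gamma_v>0$, let $u_v$ be the weighting with $u_v(L_i^{(v)})=1-c_{iv}/\gamma_v$. We give $\cS_d$ the filtrations $\gamma_v(\nu_{u_v}-d)$. The indices outside $\{i_1\kdots i_p\}$ realize the minimum in the definition of $w(T)$. So the slope of $\cS_1=T^\perp$ is
\[
\mu_0:=-\frac1p\sum_{v,k}c_{kv}'=\frac{w(T)}{n-\dim T}\ge 0 .
\]
In the same way, a subspace $U^\perp$ of $\cS_1$ has slope $w(U)/(n-\dim U)$. By the definition of $T$, the space $\cS_1$ is therefore semistable. For a variety $Z\subseteq\Pp^{p-1}$ put $V_d(Z):=\cS_d/I(Z)_d$ and
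\begin{equation}\label{6.5}
g(Z,d):=\frac{\mu(V_d(Z))}{d}=\sum_v\gamma_v\Big(\frac{\bar\nu_{u_v}(V_d(Z))}{d}-1\Big).
\end{equation}

\begin{lemma}\label{l:g}
We have $g(Z,d)\ge\mu_0$. For fixed $Z,e$ and all large $d$, we have $g(Z,e)\le 2^{n+2}g(Z,d)$.
\end{lemma}

\begin{proof}
Every non-zero quotient of $\cS_d$ is a quotient of the semistable space $\cS_1^{\otimes d}$, so its slope is at least $d\mu_0\ge 0$.

Let $W\subseteq V_e(Z)$ be a subspace of maximal slope. It is semistable, of slope at least $eg(Z,e)$. Put $j:=[d/2e]$, and let $V'\subseteq V_d(Z)$ be the image of the semistable space $W^{\otimes j}\otimes\cS_1^{\otimes(d-je)}$. Multiplication does not decrease the filtrations, so $\mu(V')\ge jeg(Z,e)\ge dg(Z,e)/4$. Since $Z$ is irreducible, $\dim V'\ge\dim V_{d-je}(Z)\ge 2^{-n}\dim V_d(Z)$ for large $d$. The quotient $V_d(Z)/V'$ is zero or has slope at least $0$. The claim follows by additivity.
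\end{proof}

\section{Local parameters}\label{s7}

Let $Z\subseteq\Pp^{p-1}$ have codimension $s$. A \emph{frame of degree $e$} for $Z$ is a tuple $\ff=(f_1\kdots f_s)$ from $I(Z)_e$, together with an $s\times s$ minor $\Delta$ of its Jacobian matrix which does not vanish identically on $Z$. If $s=0$ we put $\Delta=1$ and $|\ff|_w=1$. The set $Z^\circ:=Z\setminus\{\Delta=0\}$ is smooth, and $Z$ is a component of the zero set of $\ff$. The following is a form of Eisenstein's theorem; compare \cite{Fa}.

\begin{lemma}\label{l:par}
Put $b:=2s(e-1)$. There is $\Phi(\XX,\z)\in(\OQ[\XX][[\z]])^p$, where $\z=(z_1\kdots z_{p-s})$, with the following properties.

{\rm (i)} The coefficient of $\z^\ba$ is zero or homogeneous of degree $1+(b-1)|\ba|$.

{\rm (ii)} If $\y$ lies on the cone over $Z^\circ$, then $\z\mapsto\Phi(\y,\z)$ is a local parametrization of that cone at $\y=\Phi(\y,\mathbf 0)$.

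{\rm (iii)} There is $\Theta\ge 1$ with $\log\Theta\ll n^2e^2$ such that for all $w$ and all non-zero $\y\in\Cc_w^p$, the series converges for
\[
|\z|_w<r_w(\y):=\Theta^{-\epsilon_w}|\ff|_w^{-2s}|\y|_w^{1-b},
\]
and there $|\Phi(\y,\z)-\y|_w\le|\y|_w|\z|_w/r_w(\y)$.
\end{lemma}

\begin{proof}
Split $\XX=(\XX',\XX'')$ and the Jacobian matrix as $(J',J'')$, so that $\Delta=\det J'$. By Taylor's formula,
\[
\ff(\XX'+\Delta\mathbf U,\XX''+\Delta^2\z)=\ff(\XX)+\Delta J'\mathbf U+\Delta^2\big(J''\z+\mathbf G(\XX,\mathbf U,\z)\big),
\]
where $\mathbf G$ is a tuple of polynomials of order at least $2$ in $(\mathbf U,\z)$. Solve
\begin{equation}\label{7.1}
\mathbf U=-{\rm adj}(J')\big(J''\z+\mathbf G(\XX,\mathbf U,\z)\big)
\end{equation}
by iteration in $\OQ[\XX][[\z]]$, and put $\Phi:=(\XX'+\Delta\mathbf U,\XX''+\Delta^2\z)$. Then $\ff(\Phi)=\ff(\XX)$, which gives (ii). By uniqueness in the implicit function theorem,
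\[
\Phi_{\alpha\ff}(\beta\XX,\z)=\beta\,\Phi_\ff(\XX,\alpha^{2s}\beta^{b-1}\z).
\]
This gives (i), and reduces (iii) to the case $|\ff|_w=|\y|_w=1$.

If $w$ is finite, all coefficients of $\Phi(\y,\z)$ are then integral. If $w$ is infinite, there is $C\ge 1$ with $\log C\ll n^2e^2$ which bounds $|\Delta(\y)|$ and the sum of the absolute values of the coefficients on the right of \eqref{7.1} at $\XX=\y$. For $|\z|\le(4C)^{-2}$, that right-hand side is a contraction of the polydisc $|\mathbf U|\le(4C)^{-1}$. So $\Phi$ converges there and $|\Phi-\y|\le 1$. Schwarz's lemma gives (iii) with $\Theta=16C^2$.
\end{proof}

Now let $Z_1\kdots Z_m$ have frames $\ff_l$ of degree $e$, and let $P$ be a form of multidegree $\dd$ in $m$ blocks of variables. Define $\partial_\ba P$, for $\ba=(\ba_1\kdots\ba_m)$, by
\[
P\big(\Phi_1(\XX_1,\z_1)\kdots\Phi_m(\XX_m,\z_m)\big)=\sum_\ba\partial_\ba P\cdot\z^\ba .
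\]
On the product of the cones over the $Z_l^\circ$, this is a unit times the partial derivative of order $\ba$ with respect to the local coordinates $\XX_l''$. If non-zero, it is multihomogeneous of degree at most $d_l+2ne|\ba_l|$ in block $l$, and Cauchy's inequality gives
\begin{equation}\label{7.2}
h(\partial_\ba P)\le h(P)+\sum_l\Big(d_l+|\ba_l|\big(\log\Theta+2n\,h(\ff_l)\big)\Big).
\end{equation}

\section{Equations of small degree}\label{s8}

We use multiplier ideals on $\Pp^{p-1}$ \cite[Sections 9.2--9.4]{Laz}. Let $\mathfrak a$ be generated by forms of degree at most $e$, and let $\mathcal D$ be an effective $\Qq$-divisor. By Nadel vanishing and Castelnuovo--Mumford regularity, $\cJ(\mathfrak a^c)(k)$ is globally generated for integers $k\ge ce$, and $\cJ(\mathcal D)(k)$ is globally generated for $k\ge\deg\mathcal D$.

\begin{lemma}\label{l:mi}
{\rm (i)} If $Z$ is a component of the zero set of forms of degree at most $e$, then every basis of $I(Z)_{ne}$ contains a frame for $Z$.

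{\rm (ii)} Let $Z$ have a frame of degree $e$, and let $Y\subseteq Z$ be a variety meeting $Z^\circ$. Let $F$ be a form of degree $d$ whose restriction to $Z$ is non-zero and vanishes to order at least $N\ge 1$ at each point of $Y\cap Z^\circ$. Then $I(Y)_k\ne I(Z)_k$ for $k\ge ne+nd/N$.
\end{lemma}

\begin{proof}
(i) We may assume $Z\ne\Pp^{p-1}$. Let $\mathfrak a$ be generated by the given forms, and let $c\le n$ be its log canonical threshold at the generic point of $Z$. At that point $\cJ(\mathfrak a^c)$ is non-trivial and radical, so it is the ideal of $Z$. Hence $I(Z)_{ne}$ generates this ideal at the generic point.

(ii) Put $\mathcal D:=(1-\frac1{nN})\sum_i{\rm div}f_i+\frac nN{\rm div}F$. At a point of $Z^\circ$ where $F\ne 0$, this divisor has normal crossings and coefficients less than $1$, so $\cJ(\mathcal D)$ is trivial there. At $y\in Y\cap Z^\circ$, complete the $f_i$ to local coordinates. Give the $f_i$ weight $N$ and the other coordinates weight $1$. The resulting valuation has log discrepancy $sN+\dim Z\le sN+n-1$. Its value on $F$ is at least $N$, so its value on $\mathcal D$ is at least $sN-1+n$. Hence $\cJ(\mathcal D)$ vanishes at $y$. A suitable section of $\cJ(\mathcal D)(k)$ therefore vanishes on $Y$ but not on $Z$.
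\end{proof}

For $\x\in\Pp^{p-1}$ and $e,\lambda\ge 1$, let $\cX(\x;e,\lambda)$ be the common zero set of all forms of degree at most $e$ and height at most $\lambda$ that vanish at $\x$.

\begin{lemma}\label{l:Z}
Let $Z$ be a component of $\cX(\x;e,\lambda)$ through $\x$, and suppose that $Z\subseteq\cX(\x;n^2e,(2ne)^{4n}\lambda)$. Then $Z$ has a frame $\ff$ of degree $ne$ with $\x\in Z^\circ$, and both $h(\ff)$ and $1+\ess Z$ are at most $(2ne)^{3n}\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:ht}(i), $1+\ess Z\le 2ne^n\lambda$. Lemmas \ref{l:ht}(iii) and \ref{l:mi}(i) give a frame with the stated height. Its minor $\Delta$ has degree at most $n^2e$ and height at most $nh(\ff)+n\log (n^2e)\le(2ne)^{4n}\lambda$. Since $\Delta$ does not vanish on $Z$, the hypothesis shows that $\Delta(\x)\ne 0$.
\end{proof}

\section{Geometry of numbers and the cost of differentiation}\label{s9}

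With a sufficiently large integer $A_2\ge 2$, put
\[
\kappa(e):=\min\big(A_2n^2e/\delta,\ (2e)^{A_2n}\big).
\]

\begin{lemma}\label{l:cost}
Let $t$ be critical and $\x=\x(t)$. Let $Z$ have a frame $\ff$ of degree $e$ with $\x\in Z^\circ$, and suppose that
\begin{equation}\label{9.1}
\max\big(B,\ h(\ff),\ 1+\ess Z,\ n^2e^2\big)\le\delta t .
\end{equation}
Let $d$ be large in terms of $Z,e$, and put $G:=\delta(t)+g(Z,d)$. Then the cone over $Z$ has a local parametrization $\phi(\z)$ at $\x$, defined over a number field, and there are radii $\rho_w>0$, almost all equal to $1$, such that
\[
\int\log\rho_w^{-1}\le\kappa(e)Gt,
\]
and such that for $|\z|_w<\rho_w$ the series converges and $|\phi(\z)|_{w,t}\le 2^{\epsilon_w}|\x|_{w,t}$.
\end{lemma}

\begin{proof}
Note that $\delta\le 2G$. Take any linear coordinates on $\OQ^p$, with associated norms $|\cdot|_w'$ and heights $h'$. Suppose that
\begin{equation}\label{9.2}
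\big|\log|\y|_w'-\log|\y|_{w,t}\big|\le\theta_w\quad\text{for all }w,\y,\qquad\theta:=\int\theta_w ,
\end{equation}
with almost all $\theta_w$ zero. Let $\ff'$ be a frame of degree $e$ in these coordinates whose minor does not vanish at $\x$. Apply Lemma \ref{l:par} to it, and put $\phi(\z):=\Phi(\x,\z)$ and $\rho_w:=r_w(\x)\exp(-2\theta_w)$. Then $|\phi(\z)-\x|_{w,t}\le|\x|_{w,t}$ for $|\z|_w<\rho_w$. Since $0\le h'(\x)\le h_t(\x)+\theta\le\theta$, we get
\begin{equation}\label{9.3}
\int\log\rho_w^{-1}\le O\big(ne\theta+n^2e^2+n\,h'(\ff')\big).
\end{equation}
In the original coordinates we may take $\ff'=\ff$ and, by \eqref{6.2}, $\theta\le B+nt$. Then \eqref{9.3} is $O(n^2et)$. This gives the first term in the definition of $\kappa(e)$.

For the second term we choose coordinates suited to $h_t$. Put $\Delta':=\prod_v\|\det (M_k^{(v)})_k\|_v$, so that $|\log\Delta'|\le nB$. By the absolute Minkowski theorem \cite[Proposition 9.2]{EF}, which is trivial for $p=1$, the product of the successive infima of $\exp h_t$ is at most $2^{p(p-1)/2}\Delta'\exp(p\mu_0t)$. Each infimum is at least $\exp(-\delta(t)t-1)$ by \eqref{6.4}, and $\mu_0\le g(Z,d)$. Hence there are a basis $\bb_1\kdots\bb_p$ and a real $a$ with $0<a\ll nGt$ and $h_t(\bb_j)<a$ for all $j$.

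If reals $\psi_w$ are almost all zero and $\int\psi_w>0$, then some algebraic $\alpha\ne 0$ has $\log|\alpha|_w\le\psi_w$ at all places \cite[Lemma 11.1]{EF}. After scaling the $\bb_j$ we may thus assume $\log|\bb_j|_{w,t}\le a\epsilon_w$ for all $w$. Put
\[
\chi_w:=\log\big|\det (M_k^{(v)}(\bb_j))\big|_w-t\sum_kc_{kv}'/n_v .
\]
Then $\chi_w\le(\log p!+pa)\epsilon_w$ and $\int\chi_w=\log\Delta'+p\mu_0t\ge-nB$. By the triangle inequality and Cramer's rule, the coordinates with respect to $(\bb_j)$ satisfy \eqref{9.2} with
\[
\theta_w=\big(2\log p!+(p+1)a\big)\epsilon_w-\chi_w,\qquad\theta\ll n^2Gt .
\]

It remains to find $\ff'$. Put $N:=\dim V_e(Z)\le(e+1)^{n-1}$. Choose $\y_1\kdots\y_N\in Z$, of height at most $\delta t$, such that vanishing at these points defines $I(Z)_e$. Consider a determinant $\det (F_i(\y_j))$, where the $F_i$ are monomials of degree $e$ in the new coordinates. By \eqref{9.2}, each new coordinate is $\sum_k\alpha_kM_k^{(v)}$ with $\log|\alpha_k|_w\le\theta_w-tc_{kv}'/n_v$. By multilinearity, the determinant is a sum of $p^{eN}$ terms $\alpha\det (F_i^*(\y_j))$. Here the $F_i^*$ are monomials in the $M_k^{(v)}$, and
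\[
\log|\alpha|_w\le eN\theta_w+\frac{t\gamma_v}{n_v}\sum_i\big(\nu_{u_v}(F_i^*)-e\big),
\]
the last term being absent if $\gamma_v=0$. In a non-zero term the $F_i^*$ give a basis of $V_e(Z)$, so $\sum_i\nu_{u_v}(F_i^*)\le N\bar\nu_{u_v}(V_e(Z))$. Also
\[
\log|\det (F_i^*(\y_j))|_w\le\epsilon_w\log N!+e\sum_j(\beta_w+\log|\y_j|_w).
\]
By \eqref{6.5} and Lemma \ref{l:g}, the vector of all determinants $\det (F_i(\y_j))$ therefore has height at most
\[
eN\big(\log p+\theta+tg(Z,e)+\log N+B+\delta t\big)\le(2e)^{O(n)}Gt .
\]
By Cramer's rule, $I(Z)_e$ has a basis with $h'\le(2e)^{O(n)}Gt$. The differentials of this basis at $\x$ have rank ${\rm codim}\,Z$, because those of $\ff$ do. So the basis contains a suitable frame $\ff'$, and \eqref{9.3} gives the second term.
\end{proof}

\section{A non-vanishing result}\label{s10}

\begin{prop}\label{p:prod}
There is an absolute constant $A_3$ with the following property. Let $\sigma^{-1}\ge 2ne$ be an integer and $\Omega_0:=\sigma^{-A_3n}$. For $l=1\kdots m$, let $Z_l\subseteq\Pp^{p-1}$ have a frame $\ff_l$ of degree $e$, let $\x_l\in Z_l^\circ$, and let $d_l,q_l$ be positive integers with $q_l\mid d_l$. Suppose that
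\[
d_l\ge\Omega_0d_{l+1}\quad(l<m),\qquad q_1+\cdots+q_m\le 2m .
\]
Let $P$ be a form of multidegree $\dd$, not identically zero on $\cZ:=Z_1\times\cdots\times Z_m$, such that
\begin{equation}\label{10.1}
\partial_\ba P(\x_1\kdots\x_m)=0\quad\text{whenever}\quad\sum_lq_l|\ba_l|/d_l\le 3\sigma m .
\end{equation}
Let $\Lambda\ge h(P)+\sum_ld_l(1+h(\ff_l))$. Then for some $l$ there is a form of degree $4n/\sigma$ and height at most $\Omega_0^m\Lambda/d_l$ which vanishes at $\x_l$ but not on $Z_l$.
\end{prop}

\begin{proof}
Put $x:=(\x_1\kdots\x_m)$. By Lemma \ref{l:ht}(i), $\deg Z_l\le e^n$ and $\ess Z_l\le ne^nh(\ff_l)$.

\smallskip
\emph{Step 1. There is a variety $Y$, with $x\in Y\subseteq\cZ$ and $\ess Y\le\sigma^{-O(nm)}\Lambda$, on which all $\partial_\ba P$ with $|\ba_l|\le\sigma d_l$ $(l=1\kdots m)$ vanish.}

These polynomials have degree at most $2d_l$ in block $l$. We multiply them by monomials not vanishing at $x$, so that they have multidegree $2\dd$. By \eqref{7.2}, the non-zero ones have height at most some $\Lambda_1\ll ne\Lambda$.

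Choose local parameters $z_{li}$ of $Z_l$ at $\x_l$ which are quotients of linear forms, with one denominator for each $l$. Put $r_l:=d_l/q_l$, and let $\mathfrak q\subset\mathcal O_{\cZ,x}$ be generated by the $z_{li}^{r_l}$. For a variety $Y\subseteq\cZ$, let $\mult Y$ be the Samuel multiplicity of $\mathfrak q$ in $\mathcal O_{Y,x}$, or $0$ if $x\notin Y$. Extend this additively to cycles.

Let $F$ be one of our polynomials. Give $z_{li}$ weight $1/r_l$. By \eqref{10.1}, all monomials in the expansion of $F$ at $x$ have weight at least $3\sigma m-\sigma\sum q_l\ge\sigma m$. So $F^N\in\mathfrak q^{[N\sigma m]-nm}$ for large $N$. Dividing a local domain by a non-zero element of $\mathfrak q^j$ multiplies the Samuel multiplicity by at least $j$ \cite[Theorems 14.7, 14.9]{Ma}. Letting $N\to\infty$, we obtain
\begin{equation}\label{10.2}
\mult (Y\cdot F)\ge\sigma m\mult Y\qquad\text{if }x\in Y,\ F|_Y\ne 0 .
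\end{equation}

Next we show that for $x\in Y$ and $k=\dim Y$,
\begin{equation}\label{10.3}
\mult Y\le n^k\deg Y/k!\,.
\end{equation}
Take a monomial order refining the weighted degree $\sum_l|\ba_l|/d_l$. Let $\Sigma$ be the set of $\ba$ for which $z^\ba$, as a function on $Y$, is not a combination of smaller monomials. Its complement defines a monomial ideal, so $\Sigma$ is a finite disjoint union of translates of coordinate orthants $\mathbb Z_{\ge 0}^I$. Let $\Gamma$ be the sum of $\prod_{(l,i)\in I}d_l$ over the translates with $\#I=k$. The $\ba\in\Sigma$ with all $a_{li}\le Nd_l/n$ give independent sections of $\mathcal O(N\dd)$ on $Y$. Letting $N\to\infty$, we see that always $\#I\le k$, and that $n^{-k}\Gamma\le\deg Y/k!$. On the other hand, since $r_l\le d_l$, the space $\mathcal O_{Y,x}/\mathfrak q^N$ is spanned by the $z^\ba$ with $\ba\in\Sigma$ of weighted degree at most $N+nm$. Their number is $(\Gamma+o(1))N^k/k!$. So $\mult Y\le\Gamma$, which proves \eqref{10.3}.

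Put $\Psi(Y):=(h(Y)+\Lambda_1\deg Y)/\mult Y$. Let $k_l:=\dim Z_l$ and $k_0:=\sum k_l<nm$. We have
\[
\deg\cZ\le m^{k_0}e^{nm}\prod_ld_l^{k_l},\qquad\mult\cZ=\prod_lr_l^{k_l},\qquad\prod_lq_l\le 2^m,
\]
and $h(\cZ)\le n^2me^n\Lambda\deg\cZ$ by \eqref{zh}. Hence $\Psi(\cZ)\le m^{k_0}\sigma^{-O(nm)}\Lambda$.

Start with $Y=\cZ$. If some $F$ does not vanish on $Y$, then by \eqref{bez} and \eqref{10.2} some component $Y'$ of $Y\cdot F$ through $x$ has $\Psi(Y')\le 3\Psi(Y)/(\sigma m)$. Replace $Y$ by $Y'$ and repeat. As all $F$ vanish at $x$, we end with a variety $Y$, of dimension $k$ say, on which they all vanish. By \eqref{zh} and \eqref{10.3},
\[
\ess Y\le\frac{n^k}{k!}\Psi(Y)\le\frac{(nm)^k}{k!}\,\sigma^{-O(nm)}\Lambda\le\sigma^{-O(nm)}\Lambda .
\]

\smallskip
\emph{Step 2. Let $Y_l$ be the $l$-th projection of $Y$. All $\partial_\ba P$ with $|\ba_l|\le\sigma d_l/3$ $(l=1\kdots m)$ vanish on $Y_1\times\cdots\times Y_m$.}

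We work over $\Cc$, and intersect all varieties with the open sets $Z_l^\circ$. Write $\ba\le\bb$ if $|\ba_l|\le b_l$ for all $l$. Put $j_l:=\sigma^{-6n}d_l$, $\alpha_l:=[\sigma d_l/3n]$ and
\[
\mathbf v_l:=(j_l\kdots j_l,\alpha_l,0\kdots 0),\qquad\bb^{(m)}:=\sigma\dd,\qquad\bb^{(l-1)}:=\bb^{(l)}-n\mathbf v_l,
\]
with $\alpha_l$ in position $l$. If $A_3$ is large, the $l$-th entry of $\bb^{(0)}$ is at least $\sigma d_l/3$. Let $Y^{(l)}$ be the projection of $Y$ to the first $l$ factors, $Y^{(0)}$ being a point. We prove by descending induction that the $\partial_\ba P$ with $\ba\le\bb^{(l)}$ vanish on $Y^{(l)}\times Y_{l+1}\times\cdots\times Y_m$. For $l=m$ this is Step 1.

Assume it for some $l\ge 1$, and fix a point of $Y_{l+1}\times\cdots\times Y_m$ in the last blocks. For $i=0\kdots n$, let $W_i$ be the subscheme of $W:=Y^{(l-1)}\times Z_l^\circ$ defined by the $\partial_\ba P$ with $\ba\le\bb^{(l-1)}+i\mathbf v_l$. Then $W_0\supseteq\cdots\supseteq W_n\supseteq Y^{(l)}$. Choose a nested sequence of components of the $W_i$ containing $Y^{(l)}$. Their codimensions in $W$ lie between $0$ and $n-1$. So for some $i$, the schemes $W_i$ and $W_{i+1}$ have a common component $X\supseteq Y^{(l)}$. Let $X''\supseteq Y_l$ be the closure of its projection to $Z_l^\circ$. If $X=Y^{(l-1)}\times X''$, the induction step is complete. Suppose not. Let $c$ be the codimension of $X$ in $W$, so that $1\le c<n$, and let $\ell$ be the length of $W_i$ at the generic point of $X$.

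Since $X$ dominates $Y^{(l-1)}$, we may compute $\ell$ on the generic fibre of $W\to Y^{(l-1)}$. That fibre is smooth, and $W_i$ is cut out on it by forms of degree at most $2d_l$. B\'ezout's theorem, applied to $c$ general forms of degree $2d_l$ in their ideal, gives $\ell\le e^n(2d_l)^c$.

Let $y$ be a general point of $X$. The tangent space of $X$ at $y$ maps onto those of $Y^{(l-1)}$ and $X''$, and is smaller than their product. So the normal space of $X$ is spanned by directions in $Z_l$, and some direction in $Y^{(l-1)}$ is not tangent to $X$. Hence there is a slice transversal to $X$ at $y$ which is the product of a curve germ in $Y^{(l-1)}$, with coordinate $s_0$, and a germ in $Z_l$, with coordinates $s_1\kdots s_{c-1}$. As $y$ is general, $W_i$ is Cohen--Macaulay at $y$ and meets the slice in a scheme of length $\ell$. As $y\in W_{i+1}$, the equations of $W_i$ restrict to elements of $(s_0^{j_l+1})+(s_1\kdots s_{c-1})^{\alpha_l+1}$. Thus
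\[
\ell\ge j_l\binom{\alpha_l+c-1}{c-1}\ge\sigma^{-6n}d_l\Big(\frac{\sigma d_l}{3n^2}\Big)^{c-1}>e^n(2d_l)^c,
\]
a contradiction.

\smallskip
\emph{Step 3.} For $l=0\kdots m$, consider the assertion that $\partial_\ba P$ vanishes on $Y_1\times\cdots\times Y_l\times Z_{l+1}\times\cdots\times Z_m$ for all $\ba\le\frac\sigma3(d_1\kdots d_l,0\kdots 0)$. It is false for $l=0$ and true for $l=m$. Choose $l$ such that it holds for $l$ and fails for $l-1$. Take a derivative witnessing the failure, and substitute suitable points in the blocks other than $l$. We obtain a form of degree $d_l$ whose restriction to $Z_l$ is non-zero and vanishes to order greater than $\sigma d_l/3$ on $Y_l\cap Z_l^\circ$.

By Lemma \ref{l:mi}(ii), $I(Y_l)_k\ne I(Z_l)_k$ for $k=4n/\sigma$. Since $\ess Y_l\le\ess Y/d_l$, Lemma \ref{l:ht}(iii) gives a basis of $I(Y_l)_k$ of height at most $\sigma^{-O(nm)}\Lambda/d_l$. One of its members is the required form.
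\end{proof}

\section{Construction of the auxiliary polynomial}\label{s11}

Let $Z_1\kdots Z_m\subseteq\Pp^{p-1}$ be varieties, $d_1\kdots d_m$ positive integers, and $0<\eta<1$. Put $V:=\bigotimes_lV_{d_l}(Z_l)$. For a weighting $u$, let $\iota_u$ be the tensor product of the filtrations $\nu_u/d_l$, either on $V$ or on $\bigotimes_l\cS_{d_l}$. Let $\bar\iota_u$ be its mean on $V$.

Put $u^{(j)}:=2^j[2^{-j}u]$ for $j\in\mathbb Z$. Define $j_0,J$ by $\eta/2<2^{j_0}\le\eta$ and $n<2^J\le 2n$, so that $u^{(J)}=0$. Let $\cN$ be the set of all weightings $u^{(j_0)}$. Choosing first a basis containing the support, and then the values, we find $\#\cN\le(9R/\eta)^n$.

\begin{lemma}\label{l:chain}
The elements $P\in V$ such that
\begin{equation}\label{11.1}
\iota_u(P)\ge(1-\eta)\bar\iota_u-20\eta^{-1}n\log R
\end{equation}
for all $u\in\cN$ form a subspace of dimension at least $\frac12\dim V$.
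\end{lemma}

\begin{proof}
The pairs $(j,u^{(j)})$ with $j_0\le j\le J$ form a tree, in which the parent of $(j,u^{(j)})$ is $(j+1,u^{(j+1)})$. Let $k_i$ be the number of forms $L$ for which $2^i$ occurs in the binary expansion of $u(L)$. To the node $(j,u^{(j)})$ attach
\[
x_j:=\sum_{i=j}^{J-1}(k_i\log R+3),\qquad\tau_j:=(1-\eta)\bar\iota_{u^{(j)}}-\eta^{-1}\sum_{i=j}^{J-1}2^ix_i,
\]
and the subspace $\{\iota_{u^{(j)}}\ge\tau_j\}$ of $V$. At the root this is $V$ itself. Since $\sum_i2^ik_i\le n$,
\[
\sum_j2^jx_j\le\sum_{i<J}2^{i+1}(k_i\log R+3)\le 2n\log R+12n\le 20n\log R .
\]
So it suffices to bound the codimension of the intersection of all these subspaces.

Fix a node other than the root. In each $V_{d_l}(Z_l)$ take a basis adapted to both $\nu_{u^{(j)}}$ and $\nu_{u^{(j+1)}}$. Pick one element from each basis, uniformly and independently, and let $\xi_l$ be the value of $(\nu_{u^{(j)}}-\nu_{u^{(j+1)}})/(2^jd_l)$ on it. We have $0\le\xi_l\le 1$, since $0\le u^{(j)}-u^{(j+1)}\le 2^j$. Let $M$ be the expectation of $\sum\xi_l$. On $[0,1]$ we have $\exp(-\eta\xi)\le 1-\eta(1-\eta)\xi$, so Markov's inequality gives
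\[
\Prob\Big(\sum_l\xi_l<(1-\eta)M-x_j/\eta\Big)\le\exp(-x_j).
\]
Now $\tau_j-\tau_{j+1}=2^j((1-\eta)M-x_j/\eta)$. Hence at most $\exp(-x_j)\dim V$ vectors of the product basis lie in the subspace of the parent but not in that of the node. If we intersect the subspaces in order of decreasing $j$, each node therefore lowers the dimension by at most $\exp(-x_j)\dim V$.

A node at level $j$ is determined by $J-j$ subsets of $\{L_1\kdots L_r\}$, of sizes $k_j\kdots k_{J-1}$. So the sum of $\exp(-x_j)$ over all nodes other than the root is at most
\[
\sum_{k\ge 1}\big((1+R^{-1})^r\exp(-3)\big)^k<\tfrac12 .\qedhere
\]
\end{proof}

\begin{prop}\label{p:aux}
Let $\lambda_l>\ess Z_l$ for $l=1\kdots m$. There is a tuple $\mathbf P=(P_u)_{u\in\cN}$ of forms of multidegree $\dd$, all with the same non-zero image in $V$, such that $P_u$ satisfies \eqref{11.1} in $\bigotimes_l\cS_{d_l}$, and
\[
h(\mathbf P)\ll(9R/\eta)^n\sum_ld_l(\lambda_l+B).
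\]
\end{prop}

\begin{proof}
Let $u\in\cN$. Each step of the filtration $\nu_u$ on $\cS_{d_l}$ is spanned by monomials in a basis \eqref{6.1}. So we can choose such monomials whose images form an adapted basis of $V_{d_l}(Z_l)$, with unchanged values of $\nu_u$. Write $P_u$ as a combination, with unknown coefficients, of those products of the chosen monomials that satisfy \eqref{11.1}. There are at most $\#\cN\cdot\dim V$ unknowns in all.

Impose the equations $P_u(y)=P_{u'}(y)$ for all $u,u'$ and all $y\in\prod Z_l$ with $h(\y_l)<\lambda_l$ for each $l$. These points are dense. So by Lemma \ref{l:chain} the solution space has dimension at least $\frac12\dim V$, and a non-zero solution has non-zero image in $V$. Since $\log\dim V\le\sum d_l\log n$, each equation has height $\ll\sum d_l(\lambda_l+B)$. Apply Lemma \ref{l:ht}(ii). Passing from the coefficients to the norms $|P_u|_w$ adds at most $2B\sum d_l$ to the height.
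\end{proof}

\section{Proof of Theorem \ref{t:int}}\label{s12}

Put $\eta:=\delta/24$ and $m:=\lceil 20n\eta^{-2}\log R\rceil$. Then $3m\le m_0$ and $(9R/\eta)^n\le 2^m$. Define
\[
e_0:=1,\qquad\sigma_j^{-1}:=\lceil 12\kappa(ne_j)\rceil,\qquad e_{j+1}:=4n/\sigma_j\qquad(0\le j<2n).
\]
Then $\sigma_j^{-1}\ge 2n^2e_j$. We have both $e_{j+1}\ll n^4e_j/\delta$ and $\log e_{j+1}\ll n\log (2ne_j)$. Hence $\log e_{2n}$ is at most $O(n\log (n/\delta))$, and also at most $n^{O(n)}$. With $A_4$ sufficiently large, put
\[
\Omega:=e_{2n}^{A_4n},\qquad\Xi:=\Omega^{3m},\qquad t_*:=\Xi^{2n+1}B .
\]
We choose $A$ in \eqref{2.4} so large that $\omega_0\ge\Omega^{10n}$.

\begin{prop}\label{p:main}
There do not exist critical numbers $t_1\kdots t_{2m}$ with $t_1\ge t_*$ and $t_{l+1}\ge\Omega t_l$ for $l<2m$.
\end{prop}

\begin{proof}
Suppose they exist, and put $\x_l:=\x(t_l)$.

\emph{The subvarieties.} For each $l$, the sets
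\[
\cX_{lj}:=\cX(\x_l;e_j,\Xi^{j-2n-1}t_l)\qquad(j=0\kdots 2n)
\]
decrease with $j$, and their local dimension at $\x_l$ drops at most $n-1$ times. So there is $j<2n$ such that, for at least $m$ indices $l$, it does not drop between $j$ and $j+1$. Keep $m$ of these indices and renumber them $1\kdots m$ in increasing order. Then $\cX_{lj}$ and $\cX_{l,j+1}$ have a common component $Z_l$ through $\x_l$. Put
\[
\zeta:=\Xi^{j-2n-1}\le\Xi^{-2},\qquad e:=ne_j,\qquad\sigma:=\sigma_j .
\]
Note that $B\le\zeta t_l$. By Lemma \ref{l:Z}, $Z_l$ has a frame $\ff_l$ of degree $e$ with $\x_l\in Z_l^\circ$, and $h(\ff_l)$ and $1+\ess Z_l$ are at most $\lambda_l:=\Omega\zeta t_l$. Since $n^2e^2\le\Omega\le\lambda_l\le\delta t_l$, condition \eqref{9.1} holds.

\emph{The polynomial.} Let $D$ be a large real; $o(D)$ refers to $D\to\infty$ with all the above data fixed. Let $d_l$ be the least multiple of $m!$ with $d_lt_l\ge D$. Then $d_lt_l=D+o(D)$ and $d_l/d_{l+1}\ge\Omega/2\ge\Omega_0$, with $\Omega_0$ as in Proposition \ref{p:prod}. Put $g_l:=g(Z_l,d_l)$ and $G_l:=\delta(t_l)+g_l$. Take $\mathbf P$ from Proposition \ref{p:aux}, and let $P$ be any of its members. Then
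\begin{equation}\label{12.1}
h(\mathbf P)+\sum_ld_l\big(3B+h(\ff_l)\big)\le\Lambda:=\Omega^{2m}\zeta D\le D .
\end{equation}

If $\gamma_v>0$, put $P_v:=P_u$ with $u=u_v^{(j_0)}$. Since $0\le u_v-u\le\eta$, our choice of $m$ gives
\[
\iota_{u_v}(P_v)\ge\tau_v:=(1-\eta)\bar\iota_{u_v}-2\eta m .
\]
If $\gamma_v=0$, put $P_v:=P$ and $\tau_v:=0$. By \eqref{6.5} and $\sum\gamma_v\le 1$,
\begin{equation}\label{12.2}
\sum_v\gamma_v(m-\tau_v)\le 3\eta m-(1-\eta)\sum_lg_l\le\tfrac14\sum_l\delta(t_l)-\tfrac34\sum_lg_l .
\end{equation}
Expand $P_v$ in monomials $\prod_{l,k}M_k^{(v)}(\XX_l)^{a_{lk}}$. There are at most $n^{\sum d_l}$ of them, and each coefficient has absolute value at most $|\mathbf P|_w\exp(\beta_w\sum d_l)$. Each monomial that occurs has
\[
\sum_{l,k}t_la_{lk}c_{kv}'\le\gamma_v\big(D(m-\tau_v)+o(D)\big).
\]
Hence for all $\y_l\in\Cc_w^p$,
\begin{equation}\label{12.3}
\begin{split}
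\log|P_v(\y_1\kdots\y_m)|_w\le{}&\log|\mathbf P|_w+\sum_ld_l\big(2\beta_w+\log|\y_l|_{w,t_l}\big)\\
&+\frac{\gamma_v}{n_v}\big(D(m-\tau_v)+o(D)\big).
\end{split}
\end{equation}

\emph{The contradiction.} Let $\phi_l$ be the parametrizations of Lemma \ref{l:cost}. The series $P_v(\phi_1(\z_1)\kdots\phi_m(\z_m))$ does not depend on $v$. Suppose that its coefficient of $\z^\ba$ is non-zero. Estimate this coefficient at each place by \eqref{12.3} and Cauchy's inequality, and apply the product formula. With \eqref{6.4}, \eqref{12.1} and \eqref{12.2} we get
\[
0\le\Lambda-\tfrac34D\sum_lG_l+o(D)+\kappa(e)\sum_l|\ba_l|G_lt_l .
\]
Here $\Lambda\le D$, $\sum G_l\ge\delta m/2\ge 8$ and $t_l<2D/d_l$. So for large $D$,
\[
\sum_l\frac{G_l|\ba_l|}{d_l}>\frac{1}{4\kappa(e)}\sum_lG_l\ge 3\sigma\sum_lG_l .
\]
Put $q_l:=\lceil mG_l/\sum_kG_k\rceil$. Then $q_l\le m$, so $q_l\mid d_l$. Further $\sum q_l\le 2m$ and $\sum q_l|\ba_l|/d_l>3\sigma m$. Thus all coefficients with $\sum q_l|\ba_l|/d_l\le 3\sigma m$ vanish. This property is independent of the parametrizations of the factors, so \eqref{10.1} holds.

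By Proposition \ref{p:prod}, for some $l$ there is a form of degree $e_{j+1}$ and height at most $\Omega^m\Lambda/d_l\le\Xi\zeta t_l$ which vanishes at $\x_l$ but not on $Z_l$. This contradicts $Z_l\subseteq\cX_{l,j+1}$.
\end{proof}

We now cover the critical numbers $t\ge t_*$ by intervals $[\tau_i,\Omega^2\tau_i)$, taking for $\tau_i$ the infimum of those not yet covered. Each $[\tau_i,\Omega\tau_i)$ contains a critical number. So by Proposition \ref{p:main}, fewer than $2m$ intervals are needed. Since $t_*\ge 4B/\delta$, by \eqref{6.3} this accounts for all $Q$ with $\Pi(Q)\not\subset T$ and $\log Q\ge t_*$.

Finally, $\log C_0\ge(2R)^{-1}\log 2H_\LL$, whence
\[
1\le t_*/\log C_0\le 2R^{A_1n+1}\Omega^{3m(2n+1)}\le\Omega^{10nm}\le\omega_0^m .
\]
So $m$ further intervals $[Q,Q^{\omega_0})$ cover $[C_0,\exp t_*)$. We have used at most $3m\le m_0$ intervals, and may add arbitrary further ones. This proves Theorem \ref{t:int}.\qed

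\section{Proof of Theorem \ref{t:low}}\label{s13}

In this section put
\[
r:=[2R/n]\ge 4,\qquad k:=\max\big(1,[10^{-3}\delta^{-2}\log r]\big).
\]
Then $[n/2]\,k\ge 10^{-4}n\delta^{-2}\log (R/n)$. We shall construct $[n/2]\,k$ parameters $Q$.

\begin{lemma}\label{l:prob}
Let $U_1\kdots U_k$ be independent and uniform on $[0,1]$, and let $u_i\ge 0$ have sum $1$. Then $\Prob(\sum u_iU_i\le\frac12-\delta)\ge 3/(2r)$.
\end{lemma}

\begin{proof}
For $k=1$ this is clear, so let $k\delta^2\le 10^{-3}\log r$. Hyperplane sections of the unit cube have volume at most $\sqrt2$ \cite{Ba}, so $\sum u_iU_i$ has density at most $\sqrt{2k}$. If $r<20$, the probability is thus at least $\frac12-\delta\sqrt{2k}\ge\frac38$.

Let $r\ge 20$. If we give each $U_i$ the density $1-12\delta(x-\frac12)$ instead, then $\sum u_iU_i$ is log-concave with mean $\frac12-\delta$. Our event then has probability at least $\exp(-1)$ \cite[Lemma 5.4]{LV}. By the Cauchy--Schwarz inequality, its original probability is at least $\exp(-2)(1+12\delta^2)^{-k}\ge 3/(2r)$.
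\end{proof}

We recall Dyson's Lemma in the form of Esnault and Viehweg \cite[Theorem 0.4]{EV84}. Let $F\ne 0$ be a polynomial of degree at most $d_i$ in $x_i$, where $d_1\ge\cdots\ge d_k$, and let $a_i>0$. Suppose that for $\alpha=1\kdots r$, every monomial $\prod(x_i-\alpha)^{j_i}$ occurring in $F$ has $\sum j_i/a_i\ge\tau$. Then
\begin{equation}\label{dyson}
r\Prob\Big(\sum_id_iU_i/a_i\le\tau\Big)\le\prod_i\Big(1+(r-2)\sum_{j>i}d_j/d_i\Big).
\end{equation}

\begin{lemma}\label{l:curve}
For each large integer $N$ there are positive integers $a_1\kdots a_k$ with $a_i=Na_{i+1}$, a smooth projective curve $C$ over $\OQ$, and non-constant functions $\varphi,\xi_1\kdots\xi_k$ on $C$, such that:

{\rm (i)} $a_i\deg\xi_i<\frac12(1-\delta)\deg\varphi$ for all $i$;

{\rm (ii)} for each pole of $\varphi$ there is $\alpha\in\{1\kdots r\}$ such that all $\varphi\cdot(\xi_i-\alpha)^{a_i}$ are regular there.
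\end{lemma}

\begin{proof}
First put $a_i:=N^{k-i}$. Let $X\to(\Pp^1)^k$ be a birational morphism, with $X$ smooth and projective, such that each ideal $((x_i-\alpha)^{a_i}:i\le k)$ becomes the ideal of a divisor $E_\alpha$. Put $E:=\sum_{\alpha=1}^rE_\alpha$, and let $H_i$ be the pull-back of $\mathcal O(1)$ from the $i$-th factor. We claim that some movable curve class is positive on all the classes $\frac12(1-\delta)E-a_iH_i$.

Suppose not. The cone of movable curves is dual to the pseudo-effective cone \cite[Theorem 2.2]{BDPP}. So by convex separation there are $u_i\ge 0$, with sum $1$, such that $\sum u_ia_iH_i-\frac12(1-\delta)E$ is pseudo-effective. Choose rationals $u_i'\ge u_i+\delta/2k$ with $\sum u_i'\le 1+\delta$, and a rational $\tau$ between $(\frac12-\delta)(1+\delta)$ and $\frac12(1-\delta)$. Then $\sum u_i'a_iH_i-\tau E$ is big, so some multiple $b$ of it has a non-zero section. This section is a polynomial to which \eqref{dyson} applies, with $d_i=bu_i'a_i$ and with $b\tau$ in place of $\tau$. The left-hand side is at least $3/2$ by Lemma \ref{l:prob}. As $d_{i+1}/d_i\le 4k/(\delta N)$, the right-hand side is less than $3/2$ for large $N$. This proves the claim.

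The rays of irreducible curves that move in a family covering $X$ are dense in the movable cone \cite{LX}. So we may take our class to be that of such a curve. Let $C$ be the normalization of a general member of the family, defined over $\OQ$. Let $\xi_i$ be the restriction of $x_i$, and $D_\alpha$ that of $E_\alpha$. Then the divisor of zeros of $(\xi_i-\alpha)^{a_i}$ is at least $D_\alpha$, and $a_i\deg\xi_i<\frac12(1-\delta)\sum\deg D_\alpha$. After multiplying all $a_i$ and $D_\alpha$ by a large integer, $\sum D_\alpha$ is the polar divisor of a function $\varphi$.
\end{proof}

Fix $N\ge\max(\omega,r)$ and data as in the lemma. From now on, implied constants may depend on these data. For $j=1\kdots[n/2]$ choose a large integer $M_j$ and a point $y_j\in C(\OQ)$ with $\varphi(y_j)=M_j$. Let $K$ be a number field over which everything is defined. Put
\[
\xi_{ji}:=\xi_i(y_j),\qquad Q_{ji}:=M_j^{1/2a_i}.
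\]
On a curve, heights are asymptotically proportional to degrees. So by (i) there is a fixed $\eps>0$ such that, for large $M_j$,
\begin{equation}\label{13.2}
h(\xi_{ji})\le(1-\delta-\eps)\log Q_{ji}.
\end{equation}
At every infinite place $v$ we have $|\varphi(y_j)|_v=M_j$, so $y_j$ is close to a pole of $\varphi$. By (ii) there is $\alpha_j(v)\in\{1\kdots r\}$ with
\begin{equation}\label{13.3}
|\xi_{ji}-\alpha_j(v)|_v\ll Q_{ji}^{-2}\qquad(i=1\kdots k).
\end{equation}
For large $M_j$ we have $\xi_{j1}\notin\{1\kdots r\}$. Liouville's inequality for $\xi_{j1}-\alpha$, with \eqref{13.2} and \eqref{13.3}, gives
\begin{equation}\label{13.4}
\sum_{v|\infty,\ \alpha_j(v)=\alpha}n_v<\tfrac12\qquad\text{for each }\alpha .
\end{equation}

We define $(\LL,\cc)$ in blocks of two variables. Put $L_{j,\alpha}:=X_{2j-1}-\alpha X_{2j}$. At an infinite place $v$, take $L_{j,\alpha_j(v)}$ with weight $-n_v$, and one other $L_{j,\alpha}$ $(\alpha\in\{1\kdots r\})$ with weight $n_v$. At a finite place take $L_{j,1},L_{j,2}$ with weights $0$. If $n$ is odd, add $X_n$ with weight $0$ at all places. At most $R$ forms occur, and \eqref{2.1}--\eqref{2.3} hold. Moreover $\Delta_\LL\ge 1$, and $H_\LL$ is bounded in terms of $n,R$.

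Each block has weight $0$, and by \eqref{13.4} each line in a two-dimensional block has negative weight. For a subspace $U$, let $U_j$ be the projection to block $j$ of the intersection of $U$ with the sum of the first $j$ blocks. Forms giving bases of the duals of the $U_j$ together give a basis of the dual of $U$. So $w(U)\le\sum w(U_j)\le 0$. Hence $T=\{\mathbf 0\}$.

Let $\x_{ji}$ have coordinates $(\xi_{ji},1)$ in block $j$ and $0$ elsewhere. By \eqref{13.3}, the infinite places contribute at most $-\log Q_{ji}+O(1)$ to $\log H_{\LL,\cc,Q_{ji}}(\x_{ji})$. The finite places contribute at most $h(\xi_{ji})$. By \eqref{13.2}, $\x_{ji}\in\Pi(Q_{ji})$ if $M_j$ is large. We have $Q_{j,i+1}=Q_{ji}^N$. Choosing $M_1,M_2,\ldots$ successively large enough, we also get $Q_{11}\ge C_0$ and $Q_{j+1,1}\ge Q_{jk}^{\omega}$. This proves Theorem \ref{t:low}.\qed

\medskip\noindent
{\bf Remark.} For $n=2$ the points $\x_{11}\kdots\x_{1k}$ are pairwise non-proportional, since $\frac2r\log Q_{1i}-O(1)\le h(\xi_{1i})<\log Q_{1i}$ and $N\ge r$. So at least $k\ge\frac1{2000}\delta^{-2}\log R$ subspaces may be needed in Theorem \ref{t:sub}.

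\end{document}
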